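\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\renewcommand{\O}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\bG}{\mathbf G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\X}{\mathfrak X}
\newcommand{\an}{\mathrm{an}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rH}{\mathrm H}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\git}{/\!\!/}
\newcommand{\wt}{\widetilde}
\newcommand{\cotimes}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator*{\colim}{colim}

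\theoremstyle{definition}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmpl}[thm]{Example}

\begin{document}

\title[Quotients by Reductive Groups]{Quotients of Admissible Formal Schemes and Rigid Spaces by Reductive Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Hilbert's finiteness theorem for analytic actions of reductive groups on affinoid spaces and admissible formal schemes, over any non-archimedean field. We deduce that a rigid Stein space with an action of a reductive group has a Stein quotient, and that it is the analytification of a relative affine scheme over this quotient. In characteristic zero we also obtain a slice theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

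\subsection{Overview}
Let $K$ be a field that is complete for a non-trivial valuation of rank one, with ring of integers $\O$, residue field $k=\O/\m$, and pseudo-uniformizer $\varpi$. Zavyalov \cite{Zav} constructs quotients of admissible formal schemes and adic spaces by finite groups. The groups that occur in moduli problems, however, are usually reductive of positive dimension. For schemes, their quotients are supplied by the geometric invariant theory of Hilbert, Mumford, Nagata, Haboush and Seshadri. For complex Stein spaces they were constructed by Snow \cite{Sno} and Heinzner \cite{Hei}.

This paper establishes the corresponding theory over $K$, for actions that are \emph{not} assumed to be algebraic. A reductive group scheme $G$ over $\O$ gives rise to two rigid groups. One is the analytification $G^{\an}$ of $G_K$. The other is the generic fiber $\bG\subset G^{\an}$ of the formal completion of $G$, an affinoid group that plays the role of a maximal compact subgroup. We first treat actions on admissible formal schemes, then actions of $\bG$ on affinoids, and finally actions of $G^{\an}$ on Stein spaces.

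\subsubsection{The Difficulty}
Suppose that $G$ acts on an admissible $\O$-algebra $A$. If $G$ is finite, then $A$ is integral over $A^G$, and \cite{Zav} shows that $A^G$ is admissible by a non-noetherian Artin--Tate lemma. If $G$ has positive dimension, it is not clear how to produce any invariants. Averaging is not available, even in characteristic zero.

\begin{exmpl}
Let $K=\mathbf Q_p$, and let $\SL_2$ act on itself by translation. There is a unique invariant linear form on $K[\SL_2]=K[a,b,c,d]/(ad-bc-1)$ that sends $1$ to $1$. It is defined over $\mathbf Q$, and integration over $\mathrm{SU}(2)$ shows that it sends $(ad)^n$ to $1/(n+1)$. These numbers are $p$-adically unbounded. So the affinoid algebra of $\bG$ has no continuous Reynolds operator.
\end{exmpl}

Nor can one argue directly modulo $\varpi^n$. Geometric reductivity lifts some power of an invariant of $A/\varpi$ to an invariant of $A/\varpi^n$, but it gives no bound on the exponent as $n$ grows. Finally, the translates of an element of $A$ usually span a space of infinite dimension, so it is not obvious that $\Spf A$ embeds into a representation.

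\subsubsection{The Method}
We replace functions by matrices. We find a representation $W$ of $G$ such that $\End W\otimes A/\m A$ has no higher cohomology. For an invariant $f$ of $A/\m A$, the scalar matrix $f\cdot\id_W$ then lifts to an invariant matrix over $A$. Its determinant lifts $f^{\operatorname{rk}W}$, and so takes the place of the norm used for finite groups. The same device lifts equivariant maps out of finite-dimensional representations. It follows that passage to $G$-finite vectors is an \emph{exact} functor, although passage to invariants need not be. This exactness shows that an affinoid $\bG$-space is algebraic over its quotient, and it lets us glue quotients along an exhaustion of a Stein space.

\subsubsection{Generality}
The valuation on $K$ need not be discrete. Except in the slice theorem, the characteristics of $K$ and $k$ are arbitrary. Reductive groups may be disconnected, so finite groups are included. We do not treat the bases of higher rank, or the general strongly noetherian bases, that \cite{Zav} allows for finite groups.

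\subsection{Comparison with earlier work}
Quotients by finite groups are studied in \cite[\S6.3.3]{BGR}, \cite{CT}, \cite{Han} and \cite{Zav}, and in the Stein case in \cite[Lemma 4.2.5]{PV}. Without finiteness hypotheses they need not be adic spaces \cite{FS}. Alper \cite[\S4]{Alp12} treats \emph{linearly} reductive groups acting on noetherian formal schemes. In positive residue characteristic this excludes every non-commutative connected reductive group.

The other results known to us start from an algebraic action. Burnol \cite{Bur} and Maculan \cite{Mac} develop non-archimedean Kempf--Ness theory for such actions. Formal GAGA for algebraic actions over noetherian rings is studied in \cite{AHL} and \cite[\S3]{AHTW}. For us, the existence of an algebraic structure is a conclusion. To our knowledge, even the fact that $A^G$ is affinoid is new for $G=\SL_2$ over $\mathbf Q_p$.

The main external input is the theorem of Touz\'e and van der Kallen \cite{TvdK} on finite generation of cohomology. Our $W$ is a Steinberg module. The use of Steinberg modules and determinants to produce invariants goes back to Haboush \cite{Hab}. Their cohomological properties are proposed as a tool for the local structure of stacks in \cite[after Conjecture 6.15]{AH}. The statements on Stein spaces are modeled on \cite{Sno} and \cite{Hei}, whose proofs rest on averaging. Our deduction of the slice theorem follows Luna \cite{Lun}.

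\subsection{Our results}
A \emph{reductive group} over a field or over $\O$ is an extension of a finite \'etale group scheme by a reductive group scheme with connected fibers. Throughout, $G$ is a reductive group over $\O$. A \emph{lattice} is a finite free $\O$-module $V$ with a linear action of $G$. We write $\O[V]$ for its symmetric algebra and $\O\langle V\rangle$ for the $\varpi$-adic completion. For an $\O$-module $M$ we put $\wt M=M\otimes_\O k$.

\begin{thm}[Theorems \ref{thm:finite} and \ref{thm:linear}]
Let $G$ act on an admissible $\O$-algebra $A$.
\begin{enumerate}
\item $A^G$ is admissible, and $\Spec \wt A^G\to\Spec (A^G\otimes k)$ is a finite universal homeomorphism.
\item For every finite, $\O$-flat, equivariant $A$-module $M$, the groups $\rH^i(G,M)$ are finitely presented $A^G$-modules.
\item There are a lattice $V$ and an equivariant surjection $\O\langle V\rangle\to A$.
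\end{enumerate}
\end{thm}

It follows that an admissible formal $G$-scheme has an admissible quotient as soon as its special fiber has a good quotient (Theorem \ref{thm:formal}).

A \emph{rigid space} is an adic space locally of finite type over $\Spa(K,\O)$. We write $\Sp A=\Spa(A,A^\circ)$. A \emph{closed subspace} is one defined by a coherent ideal.

\begin{defn}
Let a rigid group act on a rigid space $X$. An invariant morphism $\pi\colon X\to Y$ is a \emph{good quotient} if:
\begin{itemize}
\item[(Q1)] $\pi$ is surjective, and $\O_Y$ is the sheaf of invariants in $\pi_*\O_X$;
\item[(Q2)] the image of a stable closed subspace is the support of a closed subspace, and disjoint stable closed subspaces have disjoint images;
\item[(Q3)] every invariant morphism from $X$ to a separated rigid space factors uniquely through $\pi$.
\end{itemize}
\end{defn}

\begin{thm}[Corollary \ref{cor:affinoid} and Theorem \ref{thm:affinoid}]
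Let $\bG$ act on an affinoid space $X=\Sp A$.
\begin{enumerate}
\item $A^G$ is an affinoid algebra, and $X\to\Sp A^G$ is a good quotient.
\item The $G$-finite vectors of $A$ form a finitely generated $A^G$-algebra $\cA$, and $X$ is an affinoid open of $(\Spec\cA)^{\an}$ that meets every orbit.
\item Equivariant coherent sheaves on $X$ and on $\Spec \cA$ form equivalent categories.
\end{enumerate}
\end{thm}

Our main global result applies to every reductive group over $K$, whether or not it has good reduction.

\begin{thm}[Theorem \ref{thm:stein}]
Let $H$ be a reductive group over $K$, and let $H^{\an}$ act on a quasi-Stein space $X$.
\begin{enumerate}
\item There is a good quotient $\pi\colon X\to X\git H$. It is quasi-Stein, and it is Stein if $X$ is.
\item $X$ is equivariantly isomorphic to the analytification of a relative affine $H$-scheme of finite type over $X\git H$.
\end{enumerate}
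\end{thm}

Thus the fibers of $\pi$, and the actions on them, are algebraic. In particular, if $\O(X)^H=K$, then $X$ is the analytification of an affine $H$-scheme of finite type over $K$.

\begin{thm}[Theorem \ref{thm:slice}]
Suppose moreover that $K$ has characteristic zero. Let $x\in X(K)$ be a smooth point with closed orbit and stabilizer $H_x$, and let $N$ be the normal space to the orbit at $x$. Then a saturated neighborhood of the orbit is equivariantly isomorphic to a saturated neighborhood of the zero section of $(H\times^{H_x}N)^{\an}$.
\end{thm}

\section{Quotients of Schemes}

\subsection{Review of Classical Theory}
In this section all actions are algebraic, that is, given by comodule structures. Cohomology is computed by the Hochschild complex \cite[I.4.14]{Jan}. In particular it commutes with filtered colimits, and with flat base change over any ring that acts by equivariant endomorphisms. We use two known theorems.

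\begin{thm}[Nagata, Haboush \cite{Hab}, Seshadri \cite{Ses}; see {\cite[Main Theorem and \S9]{Alp14}}]\label{thm:git}
Let a reductive group $H$, over a field or over $\O$, act on an algebra $D$.
\begin{enumerate}
\item If $D\to D'$ is an equivariant surjection, then every invariant of $D'$ has a positive power that lifts to $D^H$.
\item The map $\Spec D\to\Spec D^H$ is surjective, and it is universal for invariant maps to schemes. Stable closed subschemes have closed images, and disjoint ones have disjoint images.
\item If $D$ is finitely generated over a noetherian ring $R$ with trivial action, then so is $D^H$. In this case $M^H$ is a finite $D^H$-module for every finite equivariant $D$-module $M$.
\end{enumerate}
\end{thm}

\begin{thm}[{\cite[Theorems 1.1 and 1.5]{TvdK}}]\label{thm:cfg}
Let $\GL_N$ act on a finitely generated $k$-algebra $D$, and let $M$ be a finite equivariant $D$-module. Then $\rH^*(\GL_N,M)$ is a noetherian $\rH^*(\GL_N,D)$-module.
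\end{thm}

The map $G\to G/G^\circ$ is smooth and affine with geometrically integral fibers. So $\O[G]$ is a projective $\O$-module by \cite[I.3.3.1]{RG}, and it is free because $\O$ is local. We fix a basis $(e_\alpha)$. For an element $x$ of a comodule we write $\rho(x)=\sum x_\alpha\otimes e_\alpha$, and we call the $x_\alpha$ the \emph{coefficients} of $x$. If $\Delta(e_\beta)=\sum_\alpha c_{\alpha\beta}\otimes e_\alpha$, the comodule axioms read
\begin{equation}\label{eq:coeff}
x=\sum_\alpha \epsilon(e_\alpha)x_\alpha,\qquad \rho(x_\alpha)=\sum_\beta x_\beta\otimes c_{\alpha\beta}.
\end{equation}
So the coefficients of $x$ span a finite subcomodule that contains $x$. Finite torsion-free $\O$-modules are free, so every torsion-free comodule is a filtered union of lattices. A lattice in $\O[G]$ that contains algebra generators defines a closed embedding $G\subset\GL_N$. We fix such an embedding, with $N\ge2$.

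The next lemma is a form of the classical semistable reduction statement; compare \cite{Ses} and \cite{Bur}. We include a proof because we need valuations of any rank.

\begin{lemma}\label{lem:ssred}
Let $C\supset K$ be an algebraically closed field, and let $C^+\subsetneq C$ be a valuation ring of $C$ containing $\O$. Let $V$ be a lattice, and let $z\colon\O[V]\to C$ be an $\O$-algebra map with $z(\O[V]^G)\subset C^+$. Then $(gz)(V)\subset C^+$ for some $g\in G(C)$.
\end{lemma}

\begin{proof}
The orbit map of $z$ gives an equivariant homomorphism $C^+[V]\to C[G]$. Let $D$ be its image, and let $\m^+\subset C^+$ be the maximal ideal. Suppose that $\m^+D=D$. Then $c^{-1}\in D$ for some non-zero $c\in\m^+$. By Theorem \ref{thm:git}(1), a power of $c^{-1}$ lifts to $C^+[V]^G=C^+\otimes\O[V]^G$. But this ring maps into $C^+$, a contradiction.

So there is a prime $\mathfrak p\subset D$ over $\m^+$. It contains a minimal prime of $D$, which comes from an irreducible component $G'$ of $G_C$. Choose a valuation ring of the function field $C(G')$ that dominates the image of $D_{\mathfrak p}$. It extends $C^+$, and the generic point of $G'$ is a solution $g$ with values in the valued field $C(G')$. The theory of algebraically closed, non-trivially valued fields is model complete \cite{Rob}. Hence there is a solution with values in $C$.
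\end{proof}

\subsection{A Vanishing Statement}
Let $p$ be the characteristic exponent of $k$.

\begin{prop}\label{prop:vanish}
Let $G_k$ act on a finitely generated $k$-algebra $D$, and let $M$ be a finite equivariant $D$-module. There is a lattice $W$, of rank a power of $p$, such that
\[
\rH^i(G_k,\End W\otimes M)=0\quad\text{for all } i>0.
\]
\end{prop}

\begin{proof}
If $k$ has characteristic zero, then $G_k$ is linearly reductive and we take $W=\O$. So assume that $p>1$.

\smallskip
\emph{Step 0. Reduction to $\GL_N$.} The quotient $\GL_{N,k}/G_k$ is affine \cite{Ric}. Hence induction is exact, and
\[
\rH^i(G_k,E\otimes M)=\rH^i(\GL_N,E\otimes\Ind M)
\]
for every $\GL_N$-module $E$ \cite[I.3.6, I.4.6, I.5.13]{Jan}. By Theorem \ref{thm:git}(3), $\Ind M=(M\otimes k[\GL_N])^{G_k}$ is finite over the finitely generated algebra $\Ind D$. So we may assume that $G=\GL_N$.

\smallskip
\emph{Step 1. A graded algebra.} Let $\mathcal F$ be the variety of complete flags $F_\bullet$ in $k^N$. It carries the ample equivariant line bundles
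\[
L=\bigotimes_{i=1}^{N-1}(\det F_i)^{-1},\qquad L'=\bigotimes_{i=1}^{N-1}\det(k^N/F_{N-i}).
\]
Put $W_n=\rH^0(\mathcal F,L^n)$, $W'_n=\rH^0(\mathcal F,L'^n)$ and $S_n=W_n\otimes W_n'$. Then $S=\bigoplus_{n\ge0} S_n$ is the section ring of $L\boxtimes L'$, so it is finitely generated.

For a pair of flags $(F,F')$, take the product of the determinants of the maps $F_i\to k^N/F'_{N-i}$. This is an invariant $s\in S_1$. Its non-vanishing locus is the variety $G/T$ of pairs of opposite flags, where $T$ is the diagonal torus. Therefore $k[G/T]=\colim_n S_n$, with transition maps given by multiplication by $s$. For every $G_k$-module $Q$ and every $i>0$ we get
\begin{equation}\label{eq:colim}
\colim_n \rH^i(G_k,Q\otimes S_n)=\rH^i(G_k,Q\otimes k[G/T])=\rH^i(T,Q)=0.
\end{equation}

Now let $n=p^r-1$. Then $W_n$ and $W'_n$ restrict to the $r$-th Steinberg module of $\SL_N$, so they are simple \cite[II.3.18]{Jan}. The non-zero invariant $s^n$ is therefore an isomorphism $W_n^\vee\simeq W_n'$. It identifies $S_n$ with $\End W_n$, and it corresponds to the identity. By Kempf's vanishing theorem \cite[II.4.5]{Jan}, $W_n$ is the reduction of the lattice $\rH^0(\mathcal F_\O,L^n)$. Its rank is $p^{rN(N-1)/2}$.

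\smallskip
\emph{Step 2. We apply finite generation to $M'=M\otimes S$.} This is a finite module over $D'=D\otimes S$. By Theorem \ref{thm:cfg}, finitely many classes generate $\rH^{>0}(G_k,M')$ over $\rH^*(G_k,D')$. Consider the equivariant $D'$-linear maps
\[
u_n\colon M'\to M'\otimes S_n,\qquad x\mapsto x\otimes s^n.
\]
By \eqref{eq:colim}, $u_n$ kills these generators when $n$ is large. So it kills all of $\rH^{>0}(G_k,M')$.

Choose such an $n$ of the form $p^r-1$, and put $E=S_n=\End W_n$. The module $M\otimes E$ is itself a direct summand of $M'$. So the map
\[
M\otimes E\to M\otimes E\otimes E,\qquad x\mapsto x\otimes\id,
\]
is zero on $\rH^{>0}$. On the other hand, the multiplication of $E$ gives it an equivariant left inverse. Hence $\rH^{>0}(G_k,M\otimes E)=0$.
\end{proof}

\section{Quotients of Admissible Formal Schemes}

\subsection{The Setup}
An $\O$-algebra $A$ is \emph{admissible} if it is flat and topologically of finite type. We use the following standard facts (\cite[\S7.3]{B}, \cite[\S3.1]{Zav}). Finite $A$-modules are $\varpi$-adically complete. A finite $A$-module that is $\O$-flat is finitely presented. A saturated submodule of a finite $A$-module, that is, one with $\O$-flat quotient, is finite.

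An \emph{action} of $G$ on a $\varpi$-adically complete module $M$ is a compatible system of actions on the quotients $M/\varpi^n$. Equivalently, it is a coassociative and counital map $\rho\colon M\to M\cotimes\O[G]$. An element $x$ still has coefficients $x_\alpha$. They now tend to zero, and \eqref{eq:coeff} still holds. The groups $\rH^i(G,M)$ are the cohomology groups of the completed Hochschild complex $C^\bullet(G,M)=M\cotimes\O[G]^{\otimes\bullet}$.

\begin{defn}
Let $G$ act on an admissible algebra $A$. An \emph{admissible module} is a finite, $\O$-flat $A$-module $M$ with a compatible action of $G$. It is \emph{acyclic} if $\rH^i(G_k,\wt M)=0$ for all $i>0$. An element of $M$ is \emph{$G$-finite} if almost all of its coefficients vanish. We write $M^{\fin}$ for the set of such elements.
\end{defn}

By \eqref{eq:coeff}, $M^{\fin}$ is the union of the images of all equivariant maps from lattices to $M$. The submodule $M^G$ is closed and saturated, so it is $\varpi$-adically complete. A short exact sequence of admissible modules induces a long exact sequence in cohomology.

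By Proposition \ref{prop:vanish}, for each admissible module $M$ there is a lattice $E=\End W$ such that $E\otimes M$ is acyclic and the rank of $W$ is a power of $p$. We say that $E$ is \emph{adapted} to $M$. Note that $\overline E=E/(\O\cdot\id)$ is again a lattice.

\begin{lemma}\label{lem:acyclic}
Let $N$ be an acyclic admissible module.
\begin{enumerate}
\item $\rH^i(G,N)=0$ for $i>0$.
\item $N^G/\varpi=(N/\varpi)^G$ and $N^G\otimes k=\wt N^G$.
\item Let $T_1,\dots,T_m$ act on $N$ through elements $f_1,\dots,f_m\in A^G$. If $\wt N^G$ is finite over $k[T]$, then $N^G$ is finite over $\O\langle T\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring $\O/\varpi$ is the filtered union of artinian local subrings $\Lambda$, obtained by localizing its finitely generated subrings. Modulo $\varpi$, all our data are finitely presented. So $G$, $A$, $N$, the actions, and the invariants $f_j$ descend to some $\Lambda$. We may assume that $G_\Lambda$ and $N_\Lambda$ are $\Lambda$-flat \cite[11.2.6]{EGA}. Let $C$ be the Hochschild complex of $N_\Lambda$. It is a $\Lambda[T]$-linear complex of flat $\Lambda$-modules.

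Let $\kappa\subset k$ be the residue field of $\Lambda$. The complex $C\otimes\kappa$ is exact in positive degrees, because $C\otimes k$ is. Every $\Lambda$-module $Q$ has a finite filtration whose graded pieces are $\kappa$-vector spaces. So $C\otimes Q$ is exact in positive degrees. The functor $Q\mapsto\rH^0(C\otimes Q)$ is therefore exact. Since it commutes with direct sums,
\begin{equation}\label{eq:bc}
\rH^0(C\otimes Q)=\rH^0(C)\otimes Q.
\end{equation}

The terms of $C^\bullet(G,N)$ are complete and torsion-free, and $C^\bullet(G,N)/\varpi=C\otimes\O/\varpi$. So (1) follows by successive approximation. The vanishing of $\rH^1(G,N)$ gives the first equality in (2), and \eqref{eq:bc} then gives the second.

For (3), formula \eqref{eq:bc} shows that $\rH^0(C)\otimes k$ is finite over $k[T]$. So $\rH^0(C)\otimes\kappa$ is finite over $\kappa[T]$. The maximal ideal of $\Lambda$ is nilpotent, so $\rH^0(C)$ is finite over $\Lambda[T]$. Hence $N^G/\varpi$ is finite over $(\O/\varpi)[T]$, and we conclude by completeness.
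\end{proof}

\subsection{Affine Case}
We fix an action of $G$ on an admissible algebra $A$.

\begin{thm}\label{thm:finite}
Let $M$ be an admissible module.
\begin{enumerate}
\item $A^G$ is admissible, and $\Spec\wt A^G\to\Spec(A^G\otimes k)$ is a finite universal homeomorphism.
\item $\rH^i(G,M)$ is a finitely presented $A^G$-module for every $i\ge0$.
\item If $K$ has characteristic zero, then a single power of $p$ kills $\rH^i(G,M)$ for all $i>0$.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1. We lift powers of invariants.} Let $E=\End W$ be adapted to $A$, and let $d$ be the rank of $W$. Take $a\in\wt A^G$. By Lemma \ref{lem:acyclic}(2), the scalar matrix $\id\otimes a$ lifts to an element $F\in(E\otimes A)^G$. Since $G$ acts on $E$ by conjugation, $\det F$ lies in $A^G$. It reduces to $a^d$.

The algebra $\wt A^G$ is finitely generated. Applying the above to its generators, we find $f_1,\dots,f_m\in A^G$ such that $\wt A^G$ is finite over $k[f_1,\dots,f_m]$. They define a map $\O\langle T\rangle\to A^G$.

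\smallskip
\emph{Step 2. $M^G$ is finite over $\O\langle T\rangle$.} From now on let $E$ be adapted to $M$. The module $(E\otimes\wt M)^G$ is finite over $\wt A^G$, hence over $k[T]$. By Lemma \ref{lem:acyclic}(3), $(E\otimes M)^G$ is finite over $\O\langle T\rangle$. The exact sequence
\begin{equation}\label{eq:shift}
0\to M\to E\otimes M\to\overline E\otimes M\to0
\end{equation}
shows that $M^G$ is saturated in $(E\otimes M)^G$. So it is finite as well.

\smallskip
\emph{Step 3. Conclusion.} For $M=A$, Step 2 shows that $A^G$ is admissible. The map $A^G\otimes k\to\wt A^G$ is injective, because $A/A^G$ is flat. By Step 1 it is finite and its image contains all $d$-th powers. Since $d$ is a power of $p$, this proves (1).

The module $M^G$ is finite over $A^G$ and $\O$-flat, so it is finitely presented. By \eqref{eq:shift} and Lemma \ref{lem:acyclic}(1), $\rH^1(G,M)$ is the cokernel of $(E\otimes M)^G\to(\overline E\otimes M)^G$, and $\rH^{i+1}(G,M)=\rH^i(G,\overline E\otimes M)$ for $i\ge1$. So (2) follows by induction on $i$. Finally, composing $M\to E\otimes M$ with the trace gives multiplication by a power of $p$. This proves (3).
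\end{proof}

\begin{thm}\label{thm:linear}
\leavevmode
\begin{enumerate}
\item There are a lattice $V$ and an equivariant surjection of algebras $\O\langle V\rangle\to A$.
\item Every admissible module is an equivariant quotient of $V\otimes A$ for some lattice $V$.
\item If $M\to M''$ is an equivariant surjection of admissible modules, then $M^{\fin}\to M''^{\,\fin}$ is surjective.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1. Every finite-dimensional subrepresentation $Q\subset\wt M$ is the image of a lattice that maps equivariantly to $M$.} The coaction embeds $Q$ into a sum $k[G]^n$ of regular representations. Lift a basis of $Q$ to $\O[G]^n$. The coefficients of the lifts span a lattice $V_0$ with an equivariant surjection $\phi\colon V_0\to Q$. We view $\phi$ as an invariant of $V_0^\vee\otimes\wt M$.

Let $E$ be adapted to $V_0^\vee\otimes M$. By Lemma \ref{lem:acyclic}(2), $\id\otimes\phi$ lifts to an invariant of $E\otimes V_0^\vee\otimes M$, that is, to an equivariant map $E^\vee\otimes V_0\to M$. The reduction of this map is $\xi\otimes v\mapsto\xi(\id)\phi(v)$. Its image is $Q$.

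\smallskip
\emph{Step 2. Proof of (1) and (2).} Apply Step 1 to a subrepresentation that generates the algebra $\wt A$. We obtain a map $\O\langle V\rangle\to A$ that is surjective modulo $\m$. As $A$ has finitely many topological generators, the map is surjective modulo some non-zero $\varpi'\in\m$. So it is surjective by completeness. The same argument with module generators proves (2).

\smallskip
\emph{Step 3. Proof of (3).} The kernel $M'$ of $M\to M''$ is saturated, so it is admissible. Let $\phi\colon V_0\to M''$ be an equivariant map from a lattice, and let $E$ be adapted to $V_0^\vee\otimes M'$. Since $\rH^1(G,E\otimes V_0^\vee\otimes M')=0$, the invariant $\id\otimes\phi$ lifts to an equivariant map $E^\vee\otimes V_0\to M$. As in Step 1, the image of this map surjects onto $\phi(V_0)$.
\end{proof}

\begin{prop}\label{prop:flat}
Let $B=A^G\to B'$ be a flat map of admissible algebras. Then $(A\cotimes_BB')^G=B'$.
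\end{prop}

\begin{proof}
Let $N$ be an acyclic admissible module, and put $N'=N\cotimes_BB'$. Each $N'/\varpi^n=N/\varpi^n\otimes_BB'$ is flat over $\O/\varpi^n$, so $N'$ is $\O$-flat. For the same reason $A\cotimes_BB'$ is admissible. By flat base change on the special fiber, $N'$ is acyclic. Lemma \ref{lem:acyclic}(2) and flat base change modulo $\varpi$ now show that $N^G\otimes_BB'\to N'^G$ is an isomorphism modulo $\varpi$. Both sides are complete and the target is torsion-free, so it is an isomorphism.

Let $E$ be adapted to $A$, and let $E_1$ be adapted to $\overline E\otimes A$. The sequence $0\to\O\to E\to E_1\otimes\overline E$ remains exact after tensoring with any $\O$-module. So $A$ is the kernel of a map of acyclic modules, and this description is preserved by $-\cotimes_BB'$. Take invariants and use the flatness of $B'$.
\end{proof}

\subsection{General Case}

\begin{thm}\label{thm:formal}
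Let $G$ act on an admissible formal $\O$-scheme $\X$. Suppose that there is an invariant affine morphism of $k$-schemes $\pi\colon\X_k\to Y_0$ with $\O_{Y_0}=(\pi_*\O_{\X_k})^G$. Then
\[
\X\git G\coloneqq\bigl(|Y_0|,(\pi_*\O_\X)^G\bigr)
\]
is an admissible formal $\O$-scheme. The morphism $\X\to\X\git G$ is affine, and it is universal for invariant morphisms to $\varpi$-adic formal schemes. The morphism $Y_0\to(\X\git G)_k$ is a finite universal homeomorphism.
\end{thm}

\begin{proof}
The claims are local on $Y_0$, so we may assume that $Y_0$ is affine. Then $\X_k$ is affine, and hence so is $\X=\Spf A$. Put $B=A^G$. Theorem \ref{thm:finite}(1) identifies $|Y_0|$ with $|\Spf B|$. Proposition \ref{prop:flat} gives $(A_{\{f\}})^G=B_{\{f\}}$ for the completed localizations at any $f\in B$. So $\X\git G=\Spf B$, and the last claim follows from Theorem \ref{thm:finite}(1).

By Theorem \ref{thm:git}(2), the special fiber of an invariant morphism factors uniquely through $Y_0$. This reduces the universal property to the case of an affine target, where it is clear.
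\end{proof}

\begin{cor}
Suppose that $\X_k$ is projective, and let $L$ be an ample $G_k$-linearized line bundle on $\X_k$. Let $\X^{\mathrm{ss}}\subset\X$ be the open formal subscheme defined by the $L$-semistable locus. Then $\X^{\mathrm{ss}}\git G$ is a proper admissible formal $\O$-scheme.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:formal} to the projective quotient $Y_0=\X_k^{\mathrm{ss}}\git G_k$. Properness descends along the finite surjection $Y_0\to(\X^{\mathrm{ss}}\git G)_k$.
\end{proof}

Here no power of $L$ is required to lift to $\X$, and $\X$ need not be algebraizable.

\section{Quotients of Rigid Spaces}

\subsection{Equivariant Models}
Let $\bG$ act on $\Sp A$. An \emph{equivariant module} is a finite $A$-module $M$ with a compatible continuous coaction $M\to M\cotimes\O[G]$. Coefficients, $M^G$ and $M^{\fin}$ are defined as before. Equivariant modules form an abelian category.

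\begin{lemma}\label{lem:model}
\leavevmode
\begin{enumerate}
\item The coefficients of a power-bounded element of $A$ are power-bounded.
\item $A=A_1[1/\varpi]$ for a $G$-stable admissible subalgebra $A_1$.
\item Every equivariant module is of the form $M_1[1/\varpi]$ for an admissible $A_1$-module $M_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $G_k$ is geometrically reduced, $(e_\alpha)$ is an orthonormal basis for the supremum norm on $\bG$, and it remains so over every finite extension of $K$. If $x\in A^\circ$, then $\rho(x)$ has supremum norm at most $1$. So $|x_\alpha(y)|\le1$ at every classical point $y$. This proves (1).

Write $A=A_0[1/\varpi]$, where $A_0$ is admissible with topological generators $x_i$. Almost all of the coefficients $x_{i\alpha}$ lie in $A_0$. The others are power-bounded, so they are integral over $A_0$. Thus $A_1=A_0[x_{i\alpha}]$ is finite over $A_0$, hence admissible. By \eqref{eq:coeff}, $\rho$ sends the $x_i$ and the $x_{i\alpha}$ into $A_1\cotimes\O[G]$. So $A_1$ is stable.

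For (3), let $M_1$ be generated over $A_1$ by finitely many generators of $M$ together with their coefficients. It is finite because the coefficients tend to zero, and it is stable by \eqref{eq:coeff}.
\end{proof}

\begin{cor}\label{cor:affinoid}
\leavevmode
\begin{enumerate}
\item $A^G$, with the subspace topology, is an affinoid algebra. For every equivariant module $M$, the $A^G$-module $M^G$ is finite.
\item There is an equivariant surjection $K\langle V\rangle\to A$ for some lattice $V$. In particular $A^{\fin}$ is dense in $A$. Every equivariant module is a quotient of $W\otimes A$ for some lattice $W$.
\item The functor $M\mapsto M^{\fin}$ is exact. If $K$ has characteristic zero, so is $M\mapsto M^G$.
\end{enumerate}
\end{cor}

\begin{proof}
Invert $\varpi$ in Theorems \ref{thm:finite} and \ref{thm:linear}. For (3), note that the image of an admissible model under an equivariant surjection is an admissible model of the target.
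\end{proof}

\subsection{Comparison of analytic and algebraic invariants}
Let $V$ be a lattice, and let $R$ be an affinoid algebra with trivial action. Finite equivariant $R[V]$-modules are understood in the algebraic sense.

\begin{prop}\label{prop:compare}
\leavevmode
\begin{enumerate}
\item $\O[V]^G$ is generated by finitely many homogeneous elements $q_1,\dots,q_m$. For each lattice $W$, the module $(W\otimes\O[V])^G$ is finite over $\O[V]^G$.
\item Let $\cM$ be a finite equivariant $R[V]$-module, and let $T_j$ act on it through $q_j$. Then the natural map
\[
\cM\otimes_{R[T]}R\langle T\rangle\to\bigl(\cM\otimes_{R[V]}R\langle V\rangle\bigr)^{\fin}
\]
is an isomorphism.
\item Suppose that each $q_j$ acts on $\cM$ as a scalar $b_j\in R$. Then the module in (2) is $\cM\otimes_RR\langle T\rangle/(T_j-b_j)$. If the $b_j$ are power-bounded, it is $\cM$.
\end{enumerate}
\end{prop}

\begin{proof}
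Put $\mathcal N=(W\otimes\O[V])^G$. The action preserves the grading, so $(W\otimes\O\langle V\rangle)^G$ is the $\varpi$-adic completion of $\mathcal N$. By Theorem \ref{thm:finite}, both claims in (1) hold modulo $\varpi$. Each graded piece of $\mathcal N$ is saturated in a lattice, so it is a finite $\O$-module. Nakayama's lemma in each degree now gives (1).

In (2), both sides are right exact in $\cM$, by Corollary \ref{cor:affinoid}(3). Since $\cM$ has a presentation by modules of the form $W\otimes R[V]$, we may assume that it is one of them. Both sides are unions of lattices. So it suffices to show that the map becomes bijective after tensoring with any lattice and taking invariants. We absorb this lattice into $W$. As $R$ is flat over $\O$ and $R\langle T\rangle$ is flat over $R[T]$, the map on invariants is
\[
\mathcal N\otimes_{\O[T]}R\langle T\rangle\to(W\otimes R\langle V\rangle)^G.
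\]
Let $R_0$ be an admissible model of $R$. Degree by degree, we see that $(W\otimes R_0\langle V\rangle)^G$ is the completion of $\mathcal N\otimes_\O R_0$. The module $\mathcal N\otimes_{\O[T]}R_0\langle T\rangle$ has the same reductions modulo $\varpi^n$. It is complete because it is finite over $R_0\langle T\rangle$. This proves (2), and (3) is a special case.
\end{proof}

\subsection{Affinoid Case}
Let $\bG$ act on $X=\Sp A$. We put
\[
B=A^G,\qquad Y=\Sp B,\qquad \cA=A^{\fin},\qquad\cX=\Spec\cA,
\]
and we fix an equivariant surjection $\iota\colon K\langle V\rangle\to A$. Schemes of finite type over an affinoid algebra are analytified relative to that algebra.

\begin{thm}\label{thm:affinoid}
\leavevmode
\begin{enumerate}
\item $\cA$ is generated by $\iota(V)$ over $B$, and $A=\cA\otimes_{B[V]}B\langle V\rangle$. Thus $X$ is the locus in $\cX^{\an}$ where $|\iota(v)|\le1$ for all $v\in V$.
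\item The functors $M\mapsto M^{\fin}$ and $\cM\mapsto\cM\otimes_\cA A$ are inverse equivalences between finite equivariant modules over $A$ and over $\cA$.
\item For any map of affinoid algebras $B\to B'$ we have $(A\cotimes_BB')^{\fin}=\cA\otimes_BB'$. If the map is flat, then $(A\cotimes_BB')^G=B'$.
\item The action map $G^{\an}\times X\to\cX^{\an}$ is surjective.
\item $\pi\colon X\to Y$ is a good quotient.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1. Proof of (1), (2) and (3).} Extend $\iota$ to a surjection $B\langle V\rangle\to A$. It is surjective on $G$-finite vectors. By Proposition \ref{prop:compare}(2), the ring $B\langle V\rangle^{\fin}$ is generated by $V$ and by invariants. Invariants map into $B$, so $B[V]\to\cA$ is surjective.

The elements $\iota(q_j)$ lie in $B$ and are power-bounded. Put $A'=\cA\otimes_{B[V]}B\langle V\rangle$. For every finite equivariant $\cA$-module $\cM$, Proposition \ref{prop:compare}(3) gives
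\begin{equation}\label{eq:unit}
(\cM\otimes_\cA A')^{\fin}=\cM.
\end{equation}
In particular the surjection $A'\to A$ is bijective on $G$-finite vectors. Its kernel is generated by $G$-finite vectors, so the kernel is zero. This proves (1).

An equivariant $A$-module $M$ has a presentation $W_1\otimes A\to W_0\otimes A\to M\to0$ with lattices $W_i$. By exactness and \eqref{eq:unit}, $M^{\fin}$ is the cokernel of $W_1\otimes\cA\to W_0\otimes\cA$. So it is finite over $\cA$, and $M^{\fin}\otimes_\cA A=M$. Together with \eqref{eq:unit} this proves (2).

By (1), $A\cotimes_BB'=(\cA\otimes_BB')\otimes_{B'[V]}B'\langle V\rangle$. So (3) follows from Proposition \ref{prop:compare}(3) with $R=B'$, and from flat base change for algebraic actions.

\smallskip
\emph{Step 2. Proof of (4).} Each point of $\cX^{\an}$ is in the image of a map $\Spa(C,C^+)\to\cX^{\an}$, where $C$ is a complete algebraically closed field. This map gives a homomorphism $z\colon\cA\to C$ with $z(B^\circ)\subset C^+$. Since $\iota(\O[V]^G)\subset B^\circ$, Lemma \ref{lem:ssred} provides an element $g\in G(C)=G^{\an}(C,C^+)$ with $(gz)(\iota V)\subset C^+$. By (1), $gz$ is a $(C,C^+)$-point of $X$.

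\smallskip
\emph{Step 3. $\pi$ satisfies (Q1) and (Q2).} Apply (3) to the affinoid opens of $Y$. This gives $\O_Y=(\pi_*\O_X)^G$. By (2), each stable closed subspace of $X$ has the form $Z=X\cap\cZ^{\an}$ for a unique stable closed subscheme $\cZ\subset\cX$. By (4), $Z$ and $\cZ^{\an}$ have the same image in $Y$. This image is the set of points whose support lies in the image of $\cZ\to\Spec B$. Indeed, a non-empty fiber of $\cZ$ over a $C$-point of $\Spec B$ has a $C$-point. Also, by (2), disjoint stable closed subspaces correspond to disjoint subschemes. So (Q2) and the surjectivity of $\pi$ follow from Theorem \ref{thm:git}(2).

\smallskip
\emph{Step 4. $\pi$ satisfies (Q3).} Let $f\colon X\to Z$ be an invariant morphism to a separated rigid space. The two induced maps $X\times_YX\to Z$ have a closed subspace $D$ as their equalizer. A classical point of $X\times_YX$ gives a finite extension $L/K$ and points $x_1,x_2\in X(L)$ with the same image in $Y(L)$. Suppose that $f(x_1)\ne f(x_2)$. The fibers of $f_L$ over these two points are then disjoint stable closed subspaces of $X_L$ whose images in $Y_L$ meet. This contradicts (Q2) over $L$. So $D$ contains all classical points, hence all points. Thus $f$ is constant on the fibers of $\pi$.

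The map $\pi$ is a surjective spectral map of spectral spaces. It is generalizing, as is every morphism of analytic adic spaces \cite[\S1.1]{Hub}. So it is a topological quotient map \cite[Lemma 2.5]{Sch}, and $f$ induces a continuous map $|Y|\to|Z|$. Cover $Y$ by affinoid opens $Y'$ that map into affinoid opens $Z'\subset Z$. The maps $\O(Z')\to\O(\pi^{-1}Y')^G=\O(Y')$ give local factorizations of $f$. They are unique by (Q1), so they glue.
\end{proof}

\subsection{Stein Case}
Following Kiehl \cite{Kie}, a rigid space is \emph{quasi-Stein} if it is an increasing union of affinoid opens $X_n$ such that $X_n$ is a Weierstrass domain in $X_{n+1}$. It is \emph{Stein} if moreover one can take $X_n\Subset X_{n+1}$. Recall from \cite[\S2.5]{Ber} that $\Sp A\Subset\Sp A'$ holds if and only if, for each $f\in A'^\circ$, there is a monic $P\in\O[T]$ such that $P(f)$ is topologically nilpotent in $A$.

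Let $Y=\bigcup\Sp B_n$ be quasi-Stein. A \emph{relative affine scheme of finite type} $\cX$ over $Y$ is a system of finitely generated $B_n$-algebras $\cA_n$ with isomorphisms $\cA_{n+1}\otimes_{B_{n+1}}B_n\simeq\cA_n$. The spaces $(\Spec\cA_n)^{\an}$ glue to a separated rigid space $\cX^{\an}$ over $Y$.

\begin{lemma}\label{lem:exhaust}
Let $\bG$ act on a quasi-Stein (resp.\ Stein) space $X$. Then the exhaustion in the definition can be chosen to consist of $\bG$-stable affinoids.
\end{lemma}

\begin{proof}
Fix $n$. By quasi-compactness there are $m\le l$ with $\bG\cdot X_n\subset X_m$ and $\bG\cdot X_m\subset X_l$. Write $X_m=\{|h_i|\le1\}$ for finitely many $h_i\in\O(X_l)$. The pullback of $h_i$ to $\bG\times X_m$ has the form $\sum h_{i\alpha}\otimes e_\alpha$, where the $h_{i\alpha}\in\O(X_m)$ tend to zero. Therefore
\[
U=\{x\in X_m : |h_{i\alpha}(x)|\le1\text{ for all }i,\alpha\}
\]
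is a Weierstrass domain in $X_m$. Since $(e_\alpha)$ is orthonormal, a point $x\in X(\overline K)$ lies in $U$ if and only if $\bG(\overline K)x\subset X_m(\overline K)$. Whether a morphism lands in an affinoid open can be checked on classical points. So $U$ is stable and contains $X_n$.

Repeat the construction, starting from $X_{m+1}$. We get $U\subset X_m\subset X_{m+1}\subset U'\subset X_{m'}$. Here $U$ is a Weierstrass domain in $X_{m'}$, hence in $U'$. If $X_m\Subset X_{m+1}$, then $U\Subset U'$.
\end{proof}

A stable Weierstrass domain is usually not a union of fibers of the quotient map. Nevertheless it induces an open immersion on quotients.

\begin{lemma}\label{lem:runge}
Let $\bG$ act on $\Sp A'$, and let $\Sp A\subset\Sp A'$ be a stable Weierstrass domain. Put $B=A^G$ and $B'=A'^G$. Then $\Sp B$ is a Weierstrass domain in $\Sp B'$, and
\[
A^{\fin}=A'^{\,\fin}\otimes_{B'}B.
\]
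If $\Sp A\Subset\Sp A'$, then $\Sp B\Subset\Sp B'$.
\end{lemma}

\begin{proof}
Put $\cA'=A'^{\,\fin}$, and write $\Sp A=\{|h_i|\le1\}$. Since $\cA'$ is dense in $A'$, we may take $h_i\in\cA'$. The coefficients of the $h_i$ span a lattice $V_1\subset\cA'$ that contains the $h_i$. By Lemma \ref{lem:model}(1), $V_1$ maps into $A^\circ$. So $\Sp A$ is the locus where $|v|\le1$ for all $v\in V_1$.

Choose an equivariant surjection $K\langle V_0\rangle\to A'$, and put $V=V_0\oplus V_1$. By Theorem \ref{thm:affinoid}(1), the map $B'[V]\to\cA'$ is surjective and $\cA'\otimes_{B'[V]}B'\langle V\rangle=A$. The generators $q_j$ of $\O[V]^G$ map to elements $b_j\in B'$. Proposition \ref{prop:compare}(3) gives
\[
A^{\fin}=\cA'\otimes_{B'}B'\langle T\rangle/(T_j-b_j).
\]
The Weierstrass localization $B'\langle T\rangle/(T_j-b_j)$ is flat over $B'$. Taking invariants, we see that it equals $B$. The last claim follows from the criterion recalled above, since $B$ carries the subspace topology.
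\end{proof}

The next theorem is the analogue of Heinzner's complexification theorem \cite{Hei}.

\begin{thm}\label{thm:complexify}
Let $\bG$ act on a quasi-Stein space $X$.
\begin{enumerate}
\item There is a good quotient $\pi\colon X\to Y$. It is quasi-Stein, and it is Stein if $X$ is.
\item There are a relative affine $G$-scheme $\cX$ of finite type over $Y$ and a $\bG$-equivariant open immersion $j\colon X\to\cX^{\an}$ over $Y$, such that $G^{\an}\cdot j(X)=\cX^{\an}$. The coordinate ring of $\cX$ over an affinoid open $Y'\subset Y$ is the ring of $G$-finite functions on $\pi^{-1}(Y')$.
\item If the action extends to $G^{\an}$, then $j$ is a $G^{\an}$-equivariant isomorphism, and $\pi$ is a good quotient for $G^{\an}$.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1. Construction.} Let $X=\bigcup U_n$ be an exhaustion as in Lemma \ref{lem:exhaust}. Put $B_n=\O(U_n)^G$, $Y_n=\Sp B_n$ and $\cA_n=\O(U_n)^{\fin}$. By Lemma \ref{lem:runge}, $Y=\bigcup Y_n$ is quasi-Stein (resp.\ Stein), and the $\cA_n$ define a relative affine $G$-scheme $\cX$. The open immersions $U_n\to(\Spec\cA_n)^{\an}$ are compatible, so they define an open immersion $j$. Its image meets every orbit by Theorem \ref{thm:affinoid}(4).

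\smallskip
\emph{Step 2. Proof of (1) and (2).} Let $Y'=\Sp B'$ be an affinoid open of $Y_n$. Then $\pi^{-1}(Y')$ is the increasing union of the affinoids $U_m\times_{Y_m}Y'$ for $m\ge n$. By Theorem \ref{thm:affinoid}(3), they all have the same ring $\cA_n\otimes_{B_n}B'$ of $G$-finite functions and the same ring $B'$ of invariants. Since each $U_n\to Y_n$ is surjective, this proves (2) and (Q1). Property (Q3) follows from (Q3) for the $U_n$.

Let $Z\subset X$ be a stable closed subspace. Then $Z\cap U_n$ comes from a unique stable closed subscheme $\cZ_n\subset\Spec\cA_n$. By uniqueness, $\cZ_n$ is the base change of $\cZ_m$ for all $m\ge n$. The description of images in Step 3 of Theorem \ref{thm:affinoid} now gives $\pi(Z)\cap Y_n=\pi(Z\cap U_n)$. So (Q2) follows from the affinoid case.

\smallskip
\emph{Step 3. Proof of (3).} The maps $(g,x)\mapsto j(gx)$ and $(g,x)\mapsto gj(x)$ have as their equalizer a closed subspace of $G^{\an}\times X$. Its ideal $\mathcal J$ vanishes on $\bG\times X$. Let $S\subset X$ be an infinitesimal neighborhood of a classical point. The image of $\mathcal J$ on $G^{\an}\times S$ is a coherent subsheaf of the free $\O_{G^{\an}}$-module $\O_{G^{\an}}\otimes_K\O(S)$. As $G^{\an}$ is smooth, the support of such a subsheaf is a union of connected components. Every component meets $\bG$, because $G/G^\circ$ is finite \'etale. So this image is zero for all $S$, and $\mathcal J=0$ by Krull's intersection theorem.

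Thus $j$ is $G^{\an}$-equivariant. Its image is then stable and meets every orbit, so $j$ is an isomorphism. In particular $\pi$ is $G^{\an}$-invariant, and (Q1)--(Q3) for $G^{\an}$ follow from those for $\bG$.
\end{proof}

\begin{thm}\label{thm:stein}
Let $H$ be a reductive group over $K$, and let $H^{\an}$ act on a quasi-Stein (resp.\ Stein) space $X$. Then there is a good quotient $\pi\colon X\to Y=X\git H$, and $Y$ is quasi-Stein (resp.\ Stein). Moreover, there are a relative affine $H$-scheme $\cX$ of finite type over $Y$ and an equivariant isomorphism $X\simeq\cX^{\an}$ over $Y$.
\end{thm}

\begin{proof}
Choose a finite Galois extension $L/K$ such that $H_L^\circ$ is split and every component of $H_L$ has an $L$-point. Then $H_L^\circ$ is the generic fiber of a reductive group over $\O_L$. Theorem \ref{thm:complexify} gives a good quotient $\pi'\colon X_L\to Y'$ for $H_L^\circ$, and an isomorphism $X_L\simeq\cX'^{\,\an}$ over $Y'$.

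The group $H(L)\rtimes\Gal(L/K)$ acts on the rigid $K$-space $X_L$ and normalizes the action of $H_L^\circ$. By (Q3), its finite quotient
\[
\Gamma=\bigl(H(L)/H^\circ(L)\bigr)\rtimes\Gal(L/K)
\]
acts on $Y'$. Apply Theorem \ref{thm:complexify} again, over $K$, to the constant group $\Gamma$. We get a good quotient $Y'\to Y$, with $Y$ quasi-Stein (resp.\ Stein). We also get exhaustions by affinoids $Y'_n=\Sp B_n'$ and $Y_n=\Sp B_n$, where $B_n=(B_n')^\Gamma$. Every vector is $\Gamma$-finite. So $B'_n$ is finitely generated and integral over $B_n$, hence finite, and $Y_n'$ is the preimage of $Y_n$ by Lemma \ref{lem:runge}. The composite $X_L\to Y$ is Galois invariant, so it descends to $\pi\colon X\to Y$. Each of (Q1)--(Q3) for $\pi$ follows by applying it to the two quotients in turn.

Let $\cA_n'$ be the coordinate ring of $\cX'$ over $Y_n'$. It is the ring of $H_L^\circ$-finite functions on $\pi'^{-1}(Y'_n)=\pi^{-1}(Y_n)_L$. So it is stable under $H(L)\rtimes\Gal(L/K)$. Every component of $H_L$ is a translate of $H_L^\circ$ by an $L$-point, so $H_L$ acts algebraically on $\cA_n'$. By Galois descent, $\cA_n'=\cA_n\otimes_KL$ for a finitely generated $B_n$-algebra $\cA_n\subset\O(\pi^{-1}Y_n)$ with an algebraic action of $H$. These algebras define $\cX$. The natural map $X\to\cX^{\an}$ becomes the isomorphism $X_L\simeq\cX'^{\,\an}$ over $L$, so it is an isomorphism.
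\end{proof}

\section{Local Structure of the Quotients}

In this section $K$ has characteristic zero and $H$ is a reductive group over $K$. So taking invariants is exact for algebraic actions of $H$.

\subsection{The Fundamental Lemma}
Let $R_1\to R_2$ be a map of affinoid algebras with trivial action. For $i=1,2$, let $\cA_i$ be a finitely generated $R_i$-algebra with an algebraic action of $H$. Let $\cI_i\subset\cA_i$ be the ideal of a closed orbit of a $K$-point, and let $y_i\in Y_i=(\Spec\cA_i^H)^{\an}$ be the image of this orbit.

\begin{lemma}\label{lem:luna}
Let $u\colon\cA_1\to\cA_2$ be an equivariant $R_1$-algebra map that induces isomorphisms $\cA_1/\cI_1^m\simeq\cA_2/\cI_2^m$ for all $m$. Then $Y_2\to Y_1$ identifies an affinoid neighborhood $\Sp B'$ of $y_2$ with an affinoid neighborhood of $y_1$, in such a way that
\[
u'\colon\cA_1\otimes_{\cA_1^H}B'\to\cA_2\otimes_{\cA_2^H}B'
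\]
is an isomorphism.
\end{lemma}

\begin{proof}
Let $W$ be a finite-dimensional representation of $H$, and let $\mathfrak n_i=\cI_i^H$ be the maximal ideal of $y_i$. Apply Theorem \ref{thm:git}(3) to the Rees algebra of $\cI_i$. It gives an integer $e\ge1$ such that the graded algebra $\bigoplus_m(\cI_i^m)^H$ and its module $\bigoplus_m(W\otimes\cI_i^m)^H$ are generated in degrees at most $e$. Hence
\[
(W\otimes\cI_i^{e(m+1)})^H\subset\mathfrak n_i^m(W\otimes\cA_i)^H\subset(W\otimes\cI_i^m)^H.
\]
So the $\mathfrak n_i$-adic completion of $(W\otimes\cA_i)^H$ is $\lim_m(W\otimes\cA_i/\cI_i^m)^H$, and $u$ induces an isomorphism between these completions.

For $W=K$ this says that $Y_2\to Y_1$ is an isomorphism on the completed local rings at $y_2$ and $y_1$. So it is an isomorphism on affinoid neighborhoods $\Sp B'$ \cite[\S7.3.3]{BGR}. Let $Q$ be the kernel or the cokernel of $u'$. For every $W$, the finite $B'$-module $(W\otimes Q)^H$ has zero completion at $y_2$. So each element of $Q$ is killed by an element of $B'$ that does not vanish at $y_2$. Apply this to finitely many generators of the ideal $\ker u'$, and to the classes of finitely many algebra generators of the target of $u'$. After we shrink $\Sp B'$ accordingly, $u'$ is bijective.
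\end{proof}

\subsection{The Slice Theorem}

\begin{thm}\label{thm:slice}
Let $H^{\an}$ act on a quasi-Stein space $X$. Let $x\in X(K)$ be a smooth point whose orbit is a closed subspace. Then the stabilizer $H_x$ is a reductive algebraic group. Put $N=T_xX/T_x(Hx)$. There are affinoid neighborhoods $Y'$ of $\pi(x)$ in $X\git H$ and $Y''$ of the origin in $(N\git H_x)^{\an}$, and an equivariant isomorphism from $\pi^{-1}(Y')$ onto the preimage of $Y''$ in $(H\times^{H_x}N)^{\an}$.
\end{thm}

\begin{proof}
By Theorem \ref{thm:stein}, the preimage of some affinoid neighborhood $\Sp B$ of $\pi(x)$ is $\cX^{\an}$, where $\cX=\Spec\cA$ is an affine $H$-scheme of finite type over $B=\cA^H$. The orbit $H/H_x$ is closed in $\cX$, hence affine. So $H_x$ is reductive by Matsushima's theorem; see \cite{Ric}.

Let $\m_x\subset\cA$ be the ideal of $x$. The completion of $\cA$ at $\m_x$ is $\widehat\O_{X,x}$, which is a power series ring. An $H_x$-equivariant section of $\m_x\to\m_x/\m_x^2$ defines an $H_x$-equivariant morphism $\phi\colon\cX\to T_xX$. It induces an isomorphism of the completed local rings at $x$ and $0$. Realize $N$ as an $H_x$-stable complement to $T_x(Hx)$, and put $S=\phi^{-1}(N)$. We obtain equivariant morphisms of affine schemes
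\[
\cX\longleftarrow H\times^{H_x}S\longrightarrow H\times^{H_x}N.
\]
Both restrict to isomorphisms on the closed orbit $H/H_x$. At the point $[1,x]$ and at its two images, the completed local rings are power series rings over $K$, and both morphisms are bijective on tangent spaces. So they induce isomorphisms of these completed local rings. By homogeneity, they induce isomorphisms on all infinitesimal neighborhoods of the orbit. Now apply Lemma \ref{lem:luna} to each morphism, and intersect the two resulting neighborhoods in $(S\git H_x)^{\an}$.
\end{proof}

\end{document}
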